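\documentclass[11pt]{amsart}

\usepackage{amssymb}

\newcommand{\p}{\partial}
\newcommand{\bo}{\partial M}
\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}

\title[The failure of Lens Rigidity for light rays]{The failure of Lens
Rigidity for light rays in the category of Smooth Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A light ray crossing a Lorentzian manifold with boundary has an entry
vector, an exit vector and an affine length. These make up the lens
data. We show that in dimension at least three no smooth Lorentzian
metric is determined by its lens data, even up to conformal
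equivalence. Every metric has arbitrarily small smooth perturbations,
supported in any given open set, which change the conformal geometry
and leave the data exactly as they were. Locally, the symplectic
condition is the only constraint on small changes of the data. It also
follows that the light ray transform has an infinite dimensional
kernel for a dense set of smooth metrics.
\end{abstract}

\maketitle

\section{An introduction, with the main result}

Let $(M,g)$ be a smooth Lorentzian manifold of dimension $1+n\geq 3$
with boundary $\bo$. A light ray is an affinely parametrized null
geodesic. For definiteness we suppose that $g$ is non-trapping, so
that each inextendible light ray is a compact segment with its ends on
$\bo$. An inward null vector $v$ at the boundary then determines a
light ray $\gamma_v$, which exits at some value $\ell(v)$ of its
parameter with velocity $\Sigma(v)$. We call $(\Sigma,\ell)$ the lens
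data of $g$.

\begin{definition}
Two metrics on $M$ which agree near $\bo$ have the same lens data if
they give rise to the same $\Sigma$ and the same $\ell$.
\end{definition}

\begin{question}\label{q}
Do the lens data determine $g$ up to isometry, or at least up to
conformal equivalence? Is this so for small perturbations of the
Minkowski metric?
\end{question}

If $g=-dt^2+h$ with $h$ independent of $t$, the light rays project to
the geodesics of $h$. Within this class, Question \ref{q} is the
Riemannian lens rigidity problem. Vargo \cite{V} solved that problem
for non-trapping analytic metrics, under a mild condition on conjugate
points. Hyperbolic trapping was later allowed in \cite{GGJ}. In two
important cases analyticity has proved unnecessary: simple surfaces
\cite{PU}, and manifolds of higher dimension with a strictly convex
foliation \cite{SUV}.

The general question concerns media which may change with time. It was
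studied by Stefanov, who obtained rigidity results for stationary
metrics \cite{S2}, and for analytic metrics near a strictly convex
boundary point \cite{S3}. Yi and Zhang \cite{YZ} proved global
theorems for analytic Lorentzian manifolds, with data that also
involve timelike geodesics. Among smooth globally hyperbolic metrics,
Minkowski space is known to be determined by the boundary data of the
wave equation \cite{ORS}, which contain more than the light rays.

There is a closely related linear problem. The light ray transform of
$f\in C_c^\infty(M)$ is
\[
L_gf(\gamma)=\int f(\gamma(s))\,ds .
\]
It measures the change in $\ell$ when $g$ is replaced by $(1+f)g$. On
compactly supported functions $L_g$ is injective in Minkowski space.
Under suitable geometric hypotheses it is also injective for analytic
metrics \cite{S1} and for stationary ones \cite{FIO}. For a general
smooth metric without conjugate points it determines the spacelike
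singularities of $f$ \cite{LOSU}. As far as we know, its injectivity
has been open even for smooth metrics close to the Minkowski metric.

We prove that both problems have a negative answer, near every metric.

\begin{theorem}\label{main}
Let $(M,g)$ be as above and let $U$ be a nonempty open subset of its
interior. There are smooth Lorentzian metrics $g'$, with $g'-g$
supported in a fixed compact subset of $U$ and arbitrarily small in
$C^\infty$, such that
\begin{itemize}
\item[(a)] $g'$ has the same lens data as $g$;
\item[(b)] $(M,g')$ is not conformally diffeomorphic to $(M,g)$;
\item[(c)] the kernel of $L_{g'}$ in $C_c^\infty(U)$ is infinite
dimensional.
\end{itemize}
\end{theorem}

Observe that $g$ may be flat or analytic, and that no convexity or
absence of conjugate points can restore uniqueness. The perturbations
depend on time in an essential way, so the theorem does not decide the
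Riemannian problem. It comes from a stronger statement,
Theorem \ref{realize} below, which says that all small local data of
the correct symplectic form actually occur. This is so although the
data are functions of $2n-1$ variables and the metric is a function of
only $n+1$.

The mechanism is as follows. A ripple in the metric which travels
faster than light is crossed transversally by every light ray. To
first order in its amplitude it is therefore almost invisible, as is
well known \cite{S1,LOSU}. To second order it has an averaged effect,
which is that of a Finsler perturbation. We show that ripples barely
faster than light can imitate any small Finsler perturbation, at a
cost polynomial in its frequency. The errors are then removed by
further ripples.

Several of the ingredients are borrowed. For Finsler metrics, the
flexibility of lens data is a theorem of Burago and Ivanov \cite{BI};
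see also \cite{ES}. The averaging is classical \cite{AKN}. Correcting
an error by the square of an oscillation is Nash's idea \cite{N1}, and
we combine it with smoothing \cite{N2} in the manner of convex
integration \cite{DS}. Part (c) is akin to Boman's example \cite{B} of
a non-injective weighted Radon transform. In that example the weight
is a free function of point and line, whereas here only the metric may
be chosen.

\section{Reducing the problem to a thin slab}

Near a point of $U$, take Gaussian coordinates
$(t,x)\in\R\times\R^n$ based on a spacelike hypersurface, so that
\[
g=-dt^2+h(t,x).
\]
We write $|\xi|$ for the norm of a covector with respect to $h(t,x)$,
and $B_r$ for the closed coordinate ball of radius $r$ in $\R^n$.

In the slice $t=0$, choose a small strongly convex geodesic ball about
the origin. Parametrize its boundary by $z\in S^{n-1}$, and let
$\phi_z$ be the distance to the point $z$. After rescaling $x$, we may
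assume that $B_4$ lies in the interior of this ball. For $x\in B_4$,
the map $z\mapsto d\phi_z(x)$ is then a diffeomorphism onto the sphere
of unit covectors at $x$. We identify all these spheres with $S^{n-1}$
by means of an orthonormal frame of $h(0,x)$.

Choose $T>0$ so small that $[-T,T]\times B_4\subset U$, and that light
rays of metrics near $g$ move by less than $1/2$ in $x$ while
$|t|\leq T$. For convenience, extend $h$ from this set so that it is
Euclidean for large $x$.

Along a light ray on which $t$ increases we record $(x,\xi,s)$, where
$\xi\neq0$ is the spatial part of the momentum and $s$ is the affine
parameter. Let $g'$ be close to $g$ and equal to it outside
$(-T,T)\times B_2$. Start from $(x,\xi,s)$ at time $0$. Follow the
light ray of $g$ back to time $-T$, then that of $g'$ to time $T$, and
then that of $g$ back to time $0$. We call the resulting map the
\emph{data} of $g'$. It has the form
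\begin{equation}\label{adm}
D(x,\xi,s)=\bigl(X(x,\xi),\ \Xi(x,\xi),\ s+Z(x,\xi)\bigr).
\end{equation}

\begin{definition}
A map \eqref{adm} is admissible if $(X,\Xi)$ is a symplectic
diffeomorphism and $X,\Xi,Z$ are positively homogeneous in $\xi$ of
degrees $0,1,-1$. It is supported in $B_r$ if it is the identity for
$x\notin B_r$.
\end{definition}

The data of a metric are admissible, because $(x,\xi)$ follows the
flow of a Hamiltonian which is homogeneous of degree one. Admissible
maps form a group. When perturbations occupy disjoint time intervals
their data compose, with the later one on the left.

Let $\|\cdot\|_k$ denote the $C^k$ norm in $(x,\xi)$, with $\xi$ in a
fixed annulus, and put $|D|_k=\|D-\id\|_k$. We shall use the usual
interpolation inequalities and the tame estimate
\begin{equation}\label{tame}
|D\circ D'|_k\leq C_k\bigl(|D|_k+|D'|_k\bigr),
\end{equation}
which holds when $|D|_1$ and $|D'|_1$ are below a fixed small constant
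\cite[Part II, \S2.2]{H}.

The metrics we construct have the form
\begin{equation}\label{metric}
g_{c,\rho}=\rho\,\bigl(-c\,dt^2+c^{-1}h\bigr),
\end{equation}
where $c$ and $\rho$ are functions of $(t,x)$. Thus we change only a
scalar wave speed and a conformal factor.

\begin{theorem}\label{realize}
Given $k$ and $0<\eps_0<T$, there are $K$ and $\eps_1>0$ with the
following property. Every admissible $D$ supported in $B_1$ with
$|D|_K\leq\eps_1$ is the data of a smooth metric $g_{c,\rho}$, where
$c-1$ and $\rho-1$ are supported in $[0,\eps_0]\times B_2$ and have
$C^k$ norm at most $\eps_0$.

If a family of such maps has a common $(X,\Xi)$ and is bounded in
every norm $|\cdot|_j$, then one function $c$ serves for the whole
family.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{realize}]
Let $U_0$ be the interior of $(-T,0)\times B_{1/2}$, and fix a point
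in it. The $j$-jets of metrics at this point form a manifold of
dimension $\frac{(n+1)(n+2)}2\binom{n+1+j}{n+1}$. Consider the jets of
the metrics $e^f\psi^*g$, where $\psi$ is any local diffeomorphism
into $M$. They form the smooth image of a manifold of dimension
\[
(n+1)\binom{n+2+j}{n+1}+\binom{n+1+j}{n+1}.
\]
Since $n\geq2$, this is the smaller number when $j$ is large, and the
image then has measure zero. Hence there is a metric $g_0$, with
$g_0-g$ supported in $U_0$ and as small as we like, whose jet is not
in the image.

Choose linearly independent $f_1,f_2,\ldots\in C_c^\infty(U_0)$ which
are small and tend to zero in $C^\infty$, and set $f_0=0$. Let $D_i$
be the data of $(1+f_i)g_0$. These maps are supported in $B_1$. They
have a common $(X,\Xi)$, because a conformal factor only
reparametrizes the null bicharacteristics. Apply
Theorem \ref{realize} to the family $D_i^{-1}$ to obtain $c$ and
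$\rho_i$. Let $g_i'$ equal $(1+f_i)g_0$ on $U_0$, equal $g_{c,\rho_i}$
on $[0,\eps_0]\times B_2$, and equal $g$ elsewhere. The data of each
$g_i'$ are the identity. We take $g'=g_0'$, and (b) holds by the
choice of $g_0$.

A light ray which meets the support of the perturbation crosses
$[-T,T]\times B_3$ from bottom to top. Since the data are the
identity, it reaches the top with the same position, velocity and
parameter as the unperturbed ray. This is true at each such passage,
which proves (a).

Finally, $g_i'=(1+F_i)g'$, where $F_i\in C_c^\infty(U)$ equals $f_i$
on $U_0$. The affine parameter of $g_i'$ is related to that of $g'$ by
$ds_i=(1+F_i)\,ds$. Both increase by the same amount over each
passage. Therefore $L_{g'}F_i=0$, which proves (c).
\end{proof}

It remains to prove Theorem \ref{realize}. Along a light ray of
\eqref{metric}, the pair $(x,\xi)$ obeys Hamilton's equations for
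$c|\xi|$, and $ds/dt=\rho/|\xi|$. To treat these equations together,
we introduce a momentum $m$ conjugate to $s$. The light rays are then
the trajectories with $m=0$ of
\begin{equation}\label{ham}
H=c\,|\xi|+\frac{m\rho}{|\xi|}.
\end{equation}
We write $H_0$ for the case $c=\rho=1$. All our Hamiltonians will be
independent of $s$, so that $m$ is conserved. They will be homogeneous
of degree one when $\xi$ and $m$ are given the degrees one and two.
Such a function $F$ generates on $\{m=0\}$ the vector field
\[
V_F=(\p_\xi F,\ -\p_xF,\ \p_mF)\big|_{m=0}.
\]
The data of $H_0+F$ are defined just as for a metric. Our convention
is $\{F,G\}=\p_\xi F\cdot\p_xG-\p_xF\cdot\p_\xi G$.

\section{Constructing a pulse and finding its averaged effect}

Let $\mu$ be a large parameter, and define $\beta\in(0,1)$ by
\[
1-\beta^2=\frac{2}{\Lambda\mu^2}.
\]
Here $\Lambda$ is a constant which will be fixed in
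Lemma \ref{kernel}. Let $I\subset[0,\mu^{-3}]$ be an open interval of
length $\tau$. Let $\alpha,\lambda>0$ satisfy
\begin{equation}\label{eta}
\eta:=\frac{\mu^2}{\lambda\tau}+\alpha\mu^3\leq\frac1\mu .
\end{equation}
Take one of the functions $\phi=\phi_z$ and set
$\vartheta=\lambda(t-\beta\phi(x))$. A \emph{pulse} is a metric
\eqref{metric} with
\[
c=1+a(t,x)\cos\vartheta,\qquad \rho=1+b(t,x)\cos\vartheta,
\]
where $a$ and $b$ are compactly supported in $I\times B_2$ and
\[
|\p_t^i\p_x^ja|+|\p_t^i\p_x^jb|\leq C_{ij}\,\alpha\,\tau^{-i}\mu^{j}.
\]
Its Hamiltonian is $H_0+P\cos\vartheta$, where $P=a|\xi|+mb/|\xi|$.

We need a notation for such bounds. Consider homogeneous Hamiltonians
$F(t,x,\xi,m,\vartheta)$ which are $2\pi$-periodic in the separate
variable $\vartheta$ and compactly supported in $I\times B_2$. They
need only be defined for $|m|\leq\gamma\mu^{-3}|\xi|^2$, where the
constant $\gamma>0$ may decrease from line to line. We write
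$F\in\cO(r)$ if, for $\xi$ in a fixed annulus, each derivative of $F$
of order $\geq0$ with respect to the scaled variables
\begin{equation}\label{scaled}
t/\tau,\quad \mu x,\quad \mu\xi,\quad \mu^3m,\quad \vartheta
\end{equation}
is bounded by a constant times $r$. The constants must not depend on
$\mu,\tau,\lambda,\alpha$ or $z$. When $F$ is used as a Hamiltonian,
$\lambda(t-\beta\phi)$ is substituted for $\vartheta$.

Along the flow of $H_0$, the phase $\vartheta$ changes at the rate
$\lambda y$, where
\[
y=1-\beta\,d\phi\cdot\p_\xi H_0 .
\]

\begin{proposition}\label{average}
Let $N\geq1$, and let $\mu$ be sufficiently large in terms of $N$. The
pulse has the same data as a Hamiltonian $H_0+W+R$, in which
$R\in\cO(\alpha\eta^N)$, the function $W$ is independent of
$\vartheta$, and
\[
W-W_0\in\cO(\alpha^2\mu^3\eta),\qquad
W_0=\frac\beta4\,d\phi\cdot\p_\xi\Bigl(\frac{P^2}{y}\Bigr)
\in\cO(\alpha^2\mu^3).
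\]
\end{proposition}

\begin{proof}
We begin with four rules of calculation.

First, division by $y$ maps $\cO(r)$ to $\cO(r\mu^2)$. Indeed, at
$t=m=0$ we have
\[
y=1-\beta+\tfrac{\beta}{2}\,|\omega-d\phi|^2,\qquad \omega=\xi/|\xi|.
\]
Thus $y\geq C^{-1}\mu^{-2}$, and
$|\p_{x,\xi}y|\leq C\sqrt y\leq C\mu y$. These inequalities persist
for $t,m=O(\mu^{-3})$. All unscaled derivatives of $y$ are bounded, so
every derivative in the variables \eqref{scaled} is $O(y)$. The rule
follows.

Second, the substitution replaces $\p_x$ by
$\p_x-\lambda\beta\,d\phi\,\p_\vartheta$, and $\lambda\geq\mu$ by
\eqref{eta}. Hence
\[
\{\cO(r),\cO(r')\}\subset\cO(rr'\lambda\mu).
\]

Third, the operator $\cD=\p_t+\{H_0,\cdot\}$ splits as
$\lambda y\,\p_\vartheta+\cD_0$. Here $\cD_0$ does not involve
$\vartheta$, and it maps $\cO(r)$ to $\cO(r/\tau)$.

Fourth, let $G\in\cO(r)$ with $r\lambda\mu\leq1/\mu$, and let
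$\Theta^u$, $0\leq u\leq1$, be its Hamiltonian flow with $t$ held
fixed. It lifts to the variables \eqref{scaled} through the equation
$d\vartheta/du=-\lambda\beta\,d\phi\cdot\p_\xi G$. In those variables
the vector field is $O(r\lambda\mu)$, together with all its
derivatives. So composition with $\Theta^u$ preserves each class
$\cO(r')$.

The maps $\Theta^u$ are the identity for $t\notin I$. Consequently the
time dependent change of variables $\Theta^1$ does not alter the data.
It takes a Hamiltonian $H$ to
$H\circ\Theta^1-\int_0^1(\p_tG)\circ\Theta^u\,du$. In other words, it
takes $H_0+F$ to $H_0+F'$, where
\[
F'=F\circ\Theta^1-\int_0^1(\cD G)\circ\Theta^u\,du .
\]

Suppose that $F=W+R\in\cO(\alpha)$, where $W$ is independent of
$\vartheta$ and $R\in\cO(r)$ has mean zero in $\vartheta$, with
$r\leq\alpha$. Let $G$ be the solution of mean zero of
$\lambda y\,\p_\vartheta G=R$. Then $G\in\cO(r\mu^2/\lambda)$, so the
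fourth rule applies. By Taylor's formula,
\begin{equation}\label{lie}
F'=W-\cD_0G+\int_0^1\Bigl(\{G,F\}-(1-u)\{G,R+\cD_0G\}\Bigr)
\circ\Theta^u\,du .
\end{equation}
The term $\cD_0G$ has mean zero and lies in
$\cO(r\mu^2/(\lambda\tau))$. The integral lies in
$\cO(r\alpha\mu^3)$. Therefore the oscillating part of $F'$ is in
$\cO(r\eta)$, and its mean differs from $W$ by $\cO(r\alpha\mu^3)$.

We perform this step $N$ times, starting from $W=0$ and
$R=P\cos\vartheta$. The final oscillating part is in
$\cO(\alpha\eta^N)$. The steps after the first change the mean by
$\cO(\alpha^2\mu^3\eta)$. In the first step
$G=P\sin\vartheta/(\lambda y)$, and the integral in \eqref{lie} is
$\frac12\{G,P\cos\vartheta\}+\cO(\alpha^2\mu^3\eta)$. Up to an error
in $\cO(\alpha^2\mu^4/\lambda)$, which is no larger, we have
\[
\{G,P\cos\vartheta\}=\beta\,d\phi\cdot
\Bigl(P\,\p_\xi\frac Py\,\sin^2\vartheta
+\frac Py\,\p_\xi P\,\cos^2\vartheta\Bigr).
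\]
The mean of this expression is $2W_0$.
\end{proof}

Let us compute $W_0$ with $h$ frozen at $t=0$. Put
$\sigma=\langle d\phi,\omega\rangle$. Then
$y=1-\beta\sigma+m\beta\sigma/|\xi|^2$, and
\[
d\phi\cdot\p_\xi|\xi|=\sigma,\qquad
d\phi\cdot\p_\xi\sigma=(1-\sigma^2)/|\xi|.
\]
On $|\xi|=1$, and modulo $m^2$, we obtain
\begin{equation}\label{effect}
W_0=\frac{a^2}4\bigl(K_1(\sigma)-3\bigr)
+m\Bigl(\frac{ab}2\bigl(K_2(\sigma)-1\bigr)
+\frac{a^2}4K_3(\sigma)\Bigr),
\end{equation}
where
\begin{gather*}
K_2=\frac2{1-\beta\sigma}-\frac{1-\beta^2}{(1-\beta\sigma)^2},\qquad
K_1=K_2+\frac2{1-\beta\sigma},\\
K_3=-\frac{\beta^2(1-\sigma^2)(1+\beta\sigma)}{(1-\beta\sigma)^3}.
\end{gather*}

For a function $w$ on $S^{n-1}$ write
$K_i*w(\omega)=\int K_i(\theta\cdot\omega)\,w(\theta)\,d\theta$, where
$d\theta$ is the invariant probability measure. This operator acts by
a scalar on the spherical harmonics of each degree. The next lemma
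will allow us to superpose pulses so as to produce any desired effect.

\begin{lemma}\label{kernel}
There are constants $\Lambda,C>0$, depending only on $n$, such that
for all large $\mu$ the eigenvalues of $K_1*$ and $K_2*$ in every
degree $l\leq\mu$ are at least $C^{-1}\mu^{3-n}$.
\end{lemma}

\begin{proof}
Let $P_l$ be the zonal polynomial of degree $l$, with $P_l(1)=1$. By
the Funk--Hecke formula, the kernel $\sigma^j$ has the eigenvalue
$e_{l,j}=\int\sigma^jP_l(\sigma)\,d\theta$, where
$\sigma=\theta\cdot\omega$. Rodrigues' formula and integration by
parts show that $e_{l,j}\geq0$, and that $e_{l,j}=0$ when $j-l$ is
odd. In particular $1/(1-\beta\sigma)$ has nonnegative eigenvalues, so
it is enough to treat $K_2$.

Put $d=(n-1)/2$ and $e_j=\int|\sigma|^j\,d\theta$. Then
$e_j\sim c_nj^{-d}$ with $c_n>0$, and
$\int|\sigma|^j(1-|\sigma|)\,d\theta\leq Ce_j/j$. On $[-1,1]$ we have
$|P_l|\leq1$, and hence $|P_l'|\leq l^2$ by Markov's inequality. It
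follows that
\begin{equation}\label{moments}
|e_{l,j}-e_j|\leq C\,\frac{l^2}{j}\,e_j\qquad\text{when $j-l$ is even.}
\end{equation}
With $Y=\Lambda\mu^2$ we have $\beta^j=(1-2/Y)^{j/2}$ and
\[
K_2=\sum_{j\geq0}2\beta^j\Bigl(1-\frac{j+1}Y\Bigr)\sigma^j .
\]
Fix $u_0\in(0,\frac12)$ so small that
\[
I_0=\int_{u_0}^\infty u^{-d}e^{-u}(1-u)\,du>0 .
\]
This is possible: as $u_0\to0$, the integral tends to $\sqrt\pi/2$ if
$n=2$, and to $+\infty$ if $n\geq3$. The terms with $j<u_0Y$
contribute a nonnegative amount to the eigenvalue, and we discard
them. In the other terms $l^2/j\leq1/(u_0\Lambda)$. We apply
\eqref{moments} to these, and compare the sum over $j\equiv l$ modulo
$2$ with an integral. The eigenvalue is found to be at least
\[
c_nY^{1-d}\bigl(I_0-C'/\Lambda-o(1)\bigr)\qquad(\mu\to\infty),
\]
where $C'$ depends only on $n$ and $u_0$. Take $\Lambda=2C'/I_0$.
\end{proof}

\section{Approximation of arbitrary data by a train of pulses}

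We now superpose pulses which travel in many directions. They are
placed in disjoint time intervals, so that their phases do not
interact. The important feature of the next statement is (ii). Each
derivative of the data costs only a factor $\mu$, although the metric
oscillates much faster.

\begin{proposition}\label{step}
There are constants $A,A_1,Q_*\geq8$, depending only on $n$, such that
the following holds for all large $\mu$. Let $Q\geq Q_*$,
$\eps=\mu^{-Q}$, $\delta=\mu^{-A}$ and $1\leq r\leq2-2/\mu$. Let
\[
E=e(x,\xi)+mZ(x,\xi)
\]
be a homogeneous Hamiltonian supported in $B_r$, with
$\|e\|_0+\|Z\|_0\leq\mu\eps$. Then there are $c$ and $\rho$, equal to
$1$ outside $[\delta,2\delta]\times B_2$, such that the data $\Psi$ of
$g_{c,\rho}$ are supported in $B_{r+2/\mu}$ and, for all $k$ and $K$,
\begin{itemize}
\item[(i)] $\|c-1\|_{C^k}+\|\rho-1\|_{C^k}\leq
C_k\,\eps^{1/2}\mu^{A_1(k+1)}$;
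\item[(ii)] $|\Psi|_k+|\Psi^{-1}|_k\leq C_k\,\mu^{k-2}$;
\item[(iii)] $\|\Psi-\id-V_E\|_0\leq C_Q\,\eps\mu^{-2}
+C_K\,\mu^{A_1-K}\bigl(\|e\|_K+\|Z\|_K\bigr)$, if $K\geq A_1$.
\end{itemize}
Only the constant $C_Q$ depends on $Q$. The function $c$ does not
depend on $Z$.
\end{proposition}

\begin{proof}
In this proof, $O(1)$ in an exponent stands for a number which depends
only on $n$. It does not depend on $k$, $Q$ or $A$.

Step 1: We smooth $E$. Restrict $e$ and $Z$ to the unit covectors of
$h(0,x)$, so that they become functions of
$(x,\omega)\in\R^n\times S^{n-1}$. Let $\Pi$ be the orthogonal
projection onto frequencies at most $\mu$ in $x$ and degrees at most
$\mu$ in $\omega$. By Sobolev's inequality,
\begin{equation}\label{smooth}
\|\Pi e\|_k\leq C_k\eps\mu^{k+O(1)},\qquad
\|e-\Pi e\|_1\leq C_K\mu^{O(1)-K}\|e\|_K
\end{equation}
for large $K$, and the same holds for $Z$. Choose $\chi(x)$ equal to
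$1$ on $B_r$ and supported in $B_{r+1/\mu}$, with
$\|\chi\|_k\leq C_k\mu^k$. Let $\bar E$ be the homogeneous Hamiltonian
equal to $\chi^2(\Pi e+m\Pi Z)$ on the unit covectors. Since
$\chi^2E=E$, the difference $V_E-V_{\bar E}$ is bounded by the last
term of (iii). So it suffices to approximate $\bar E$.

Step 2: We decompose $\bar E$ according to direction. By
Lemma \ref{kernel} there is a function $w(x,\theta)$, of degree at
most $\mu$ in $\theta$, with $K_1*w=\Pi e$. For a suitable number
$w_0=\eps\mu^{O(1)}$ it satisfies $\|w\|_k\leq C_kw_0\mu^{k-1}$. Set
$u=w_0+w$. For large $\mu$ we have $u\geq w_0/2$, and therefore
\[
\|u^{\pm1/2}\|_k\leq C_k\,w_0^{\pm1/2}\mu^k .
\]
The function $K_3*u$ also has degree at most $\mu$. Using the lemma
again, we solve
\[
K_2*v=\Pi Z-K_3*u,\qquad \|v\|_k\leq C_k\eps\mu^{k+O(1)} .
\]
Then
\begin{equation}\label{decomp}
\begin{aligned}
(K_1-3)*u&=\Pi e+i_0(x),\\
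(K_2-1)*v+K_3*u&=\Pi Z+i_1(x),
\end{aligned}
\end{equation}
where $i_0$ and $i_1$ are independent of $\omega$. Their $C^k$ norms
are at most $C_k\eps\mu^{k+O(1)}$.

Step 3: We discretize. Divide the sphere of parameters $z$ into $J$
cells of positive measure and diameter at most $\mu^{-\kappa}$, and
pick a point $z_j$ in each. Put $\theta_j(x)=d\phi_{z_j}(x)$. Let
$\nu_j(x)$ be the measure of the image of the $j$th cell under
$z\mapsto d\phi_z(x)$. This is the integral over the cell of a fixed
smooth positive Jacobian, so every derivative of $\sqrt{\nu_j}$ is
bounded uniformly in $j$ and $\mu$. Replace each convolution in
\eqref{decomp} by its Riemann sum, with nodes $\theta_j(x)$ and
weights $\nu_j(x)$. The error in $C^1(B_2\times S^{n-1})$ is at most
$C\eps\mu^{O(1)-\kappa}$. We fix $\kappa$, depending only on $n$, so
that this is at most $C\eps\mu^{-3}$. We can then take
$J\leq\mu^{O(1)}$.

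Step 4: We define the metric. Divide $[\delta,2\delta]$ into intervals
$I_0,\dots,I_J$ of length $\tau=\delta/(J+1)$, and set
$\lambda=\mu^A/\tau$. By translating and rescaling one bump function,
choose $p_j(t)$ supported in the interior of $I_j$ with
$\int p_j^2\,dt=1$. On $I_j$, for $j\geq1$, place the pulse with
$\phi=\phi_{z_j}$ and amplitudes
\[
a_j=2p_j\,\chi\sqrt{\nu_j\,u(x,\theta_j)},\qquad
b_j=p_j\,\chi\,v(x,\theta_j)\sqrt{\nu_j/u(x,\theta_j)} .
\]
On $I_0$ there is no oscillation, and we put
\[
c=1-p_0^2\chi^2i_0,\qquad \rho=1-p_0^2\chi^2i_1 .
\]
The pulses satisfy the bounds of Section 3 with
$\alpha=(\eps/\tau)^{1/2}\mu^{O(1)}$. If $A\geq8$, and $Q_*$ is large
in terms of $A$, then $\eta\leq2\mu^{2-A}$ and \eqref{eta} holds. As
$\lambda$ is at most a fixed power of $\mu$, we obtain (i) for a
suitable $A_1$. The function $c$ was built from $e$ alone. The claim
about the support of $\Psi$ holds because rays move by $O(\delta)$
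during $[0,2\delta]$.

Step 5: We estimate the data. Apply Proposition \ref{average} to each
pulse. It shows that $\Psi$ is the data of $H_0+F+R$, where $F$ does
not oscillate and $R$ is the sum of the remainders. Since
$J\tau\alpha^2\leq\eps\mu^{O(1)}$, we have
\begin{equation}\label{fields}
\begin{aligned}
\int\|V_F\|_k\,dt&\leq C_{k,N}\,\eps\mu^{k+O(1)},\\
\int\|V_R\|_k\,dt&\leq C_{k,N}\,\eta^N\lambda^{k+1}\mu^3 .
\end{aligned}
\end{equation}
The map $\Psi$ itself does not depend on $N$. It is the flow, over
$[\delta,2\delta]$, of the field $V_F+V_R$ pulled back by the
unperturbed flow from time $0$ to time $t$. That flow differs from the
identity by $O(\delta)$ in every $C^k$ norm.

Given $k$, choose $N$ so large that the second line of \eqref{fields}
is $O(\mu^{-2})$. If $Q_*$ is large, the $C^j$ norm of the pulled back
field then has integral $O(\mu^{j-2})$ for every $j\leq k$. After all
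coordinates are multiplied by $\mu$, these integrals are $O(1/\mu)$.
Gronwall's inequality, applied forwards and backwards in time, gives
(ii). This argument needs $\mu$ to exceed a bound depending on $k$.
Below that bound, (ii) follows from (i) on increasing $C_k$.

For (iii), choose $N$ instead in terms of $Q$, so that
$\int\|V_R\|_1\,dt\leq C_Q\,\eps\mu^{-2}$. The integral equation for
the flow, together with \eqref{fields}, gives
\[
\Bigl\|\Psi-\id-\int V_F\,dt\Bigr\|_0\leq
C_Q\bigl(\eps\mu^{-2}+(\delta+\eps)\,\eps\mu^{O(1)}\bigr).
\]
In $\int V_F\,dt$, replace each $W$ by $W_0$ and freeze $h$ at $t=0$.
The cost is at most $C_Q(\eta+\delta)\eps\mu^{O(1)}$. Now
\[
\int\frac{a_j^2}4\,dt=\chi^2\nu_j\,u(x,\theta_j),\qquad
\int\frac{a_jb_j}2\,dt=\chi^2\nu_j\,v(x,\theta_j).
\]
By \eqref{effect}, the pulses therefore contribute $\chi^2$ times the
Riemann sums for \eqref{decomp}. The interval $I_0$ cancels the terms
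$i_0$ and $i_1$. What remains is $V_{\bar E}+O(\eps\mu^{-2})$. We fix
$A$ so large that $(\eta+\delta)\mu^{O(1)}\leq C\mu^{-2}$, and after
that we fix $Q_*$ and $A_1$. This proves (iii).
\end{proof}

\section{That the corrections converge to a smooth metric}

To iterate Proposition \ref{step}, we must be able to pass from a map
to a Hamiltonian. This is where the symplectic condition is used.

\begin{lemma}\label{log}
Let $D$ be admissible and supported in $B_2$. Put $e=\xi\cdot(X-x)$
and $E=e+mZ$. Then $\|e\|_k+\|Z\|_k\leq C_k|D|_k$, and
\[
\|D-\id-V_E\|_0\leq C\,|D|_0\,|D|_1 .
\]
\end{lemma}

\begin{proof}
The first bound is clear. A homogeneous symplectic map satisfies
$\Xi\cdot dX=\xi\cdot dx$. Hence
\[
de=(X-x)\cdot d\xi-(\Xi-\xi)\cdot dx-(\Xi-\xi)\cdot d(X-x),
\]
and the last term is bounded by $C|D|_0|D|_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{realize}]
Each stage will reduce the error by a factor $1/\mu$, while $\mu$ is
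only raised to a power close to $1$. The error will then fall below
every power of $1/\mu$, and this makes the limit smooth.

We shall choose numbers $Q_*\leq Q_0\leq Q_1\leq\cdots$, with
$Q_{q+1}\leq Q_q+\frac12$, and a large $\mu_{-1}$. They determine
\[
\mu_q=\mu_{q-1}^{\,1+1/(4Q_q)},\qquad \eps_q=\mu_q^{-Q_q}
\qquad(q\geq0).
\]
Note that
\begin{equation}\label{gain}
\eps_{q+1}=\mu_q^{-Q_{q+1}-1/4}\geq\eps_q/\mu_q .
\end{equation}
We shall also arrange that
\begin{equation}\label{threshold}
\mu_{q-1}\geq\mu_*(Q_q),
\end{equation}
for a function $\mu_*$ to be specified. The first requirement on it is
that $\mu^{1/(4Q)}\geq\log\mu\geq3$ whenever $\mu\geq\mu_*(Q)$. By
induction, this gives $\mu_q/\mu_{q-1}\geq\log\mu_{q-1}\geq q+3$. In
particular $\sum_{q\geq0}2/\mu_q<1$.

Put $D_0=D$ and $r_0=1$. Suppose that $D_q$ is admissible, is
supported in $B_{r_q}$, and satisfies
\begin{equation}\label{induct}
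|D_q|_0\leq\eps_q .
\end{equation}
Let $E_q$ be the Hamiltonian given by Lemma \ref{log}. Apply
Proposition \ref{step} to it, with $\mu=\mu_q$ and $Q=Q_q$, to obtain
$c_q$, $\rho_q$ and $\Psi_q$. Then set
\[
D_{q+1}=\Psi_q^{-1}\circ D_q,\qquad r_{q+1}=r_q+2/\mu_q .
\]
We must verify \eqref{induct} for $q+1$.

Step 1: The high norms. As long as the norms $|D_q|_1$ remain small,
\eqref{tame} and (ii) give $|D_{q+1}|_K\leq C_K(|D_q|_K+\mu_q^K)$. For
$K\geq1$, the numbers $x_q=|D_q|_K/\mu_{q-1}^K$ therefore satisfy
\[
x_{q+1}\leq C_K\Bigl(\frac{x_q}{q+3}+1\Bigr).
\]
So they are bounded, and
\begin{equation}\label{high}
|D_q|_K\leq\Gamma_K\,\mu_{q-1}^K .
\end{equation}
Here $\Gamma_K$ depends only on $K$ and on a bound for $|D|_K$. It
does not depend on the choice of the $Q_q$ or of $\mu_{-1}$. By
interpolation, and since $Q_q\geq8$,
\[
|D_q|_1\leq C\bigl(\eps_q\,\Gamma_2\,\mu_q^2\bigr)^{1/2}\leq\mu_q^{-2},
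\]
provided $\mu_*$ is large in terms of $\Gamma_2$. Thus the smallness
needed for \eqref{tame} is available at each stage at which
\eqref{induct} holds.

Step 2: The low norm. Write $\mu,Q,\eps$ for $\mu_q,Q_q,\eps_q$, so
that $\mu_{q-1}=\mu^{1-1/(4Q+1)}$. By (ii), the maps $\Psi_q^{-1}$ are
uniformly Lipschitz. Combining Lemma \ref{log}, (iii) and
\eqref{high}, we find
\[
|D_{q+1}|_0\leq C\,\|D_q-\Psi_q\|_0
\leq C_Q\,\eps\mu^{-2}+C_K\Gamma_K\,\mu^{A_1-K/(4Q+1)} .
\]
Let $K=K(Q)$ be the least integer exceeding $(4Q+1)(A_1+Q+2)$. The
right side is then at most $(C_Q+C_K\Gamma_K)\,\eps\mu^{-2}$. Our last
requirement on $\mu_*(Q)$ is that it exceed $C_Q+C_K\Gamma_K$, as well
as the fixed constants needed to apply Proposition \ref{step} and
\eqref{tame}. Then $|D_{q+1}|_0\leq\eps/\mu\leq\eps_{q+1}$ by
\eqref{gain}, which closes the induction. Observe that $\mu_*(Q)$
depends on $D$ only through a bound for $|D|_{K(Q)}$.

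Step 3: The choice of parameters. Given $k$ and $\eps_0$, fix
$Q_0\geq Q_*$ with $Q_0/2\geq A_1(k+1)+1$, and let $K=K(Q_0)$. Compute
$\mu_*(Q_0)$ from the bound $|D|_K\leq1$. Take
$\mu_{-1}\geq\mu_*(Q_0)$ large, and let the number $\eps_1$ of the
theorem be $\mu_0^{-Q_0}$. Then \eqref{threshold} and \eqref{induct}
hold at the start. After that, put
\[
Q_{q+1}=
\begin{cases}
Q_q+\frac12&\text{if }\mu_q\geq\mu_*(Q_q+\frac12),\\
Q_q&\text{otherwise.}
\end{cases}
\]
This rule preserves \eqref{threshold}. Since $\mu_q\to\infty$, it also
forces $Q_q\to\infty$.

Step 4: The limit. Define
\[
c=1+\sum_{q\geq0}(c_q-1),\qquad \rho=1+\sum_{q\geq0}(\rho_q-1).
\]
By (i), the $q$th terms have $C^j$ norm at most
$C_j\,\mu_q^{A_1(j+1)-Q_q/2}$. Because $Q_q\to\infty$, both series
converge in every $C^j$, so $c$ and $\rho$ are smooth. For $j=k$ the
sum of these bounds is at most $C_k\sum1/\mu_q$, and the supports lie
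in $[0,2\mu_0^{-A}]\times B_2$. Both requirements of the theorem are
met if $\mu_{-1}$ is large enough.

The slabs $\mu_q^{-A}\leq t\leq2\mu_q^{-A}$ are disjoint, and each
lies to the past of its predecessor. Hence the metric formed from the
first $q$ terms has the data
\[
\Psi_0\circ\Psi_1\circ\cdots\circ\Psi_{q-1}=D\circ D_q^{-1}.
\]
As $q\to\infty$, the right side tends to $D$ by \eqref{induct}. The
left side tends to the data of $g_{c,\rho}$, since the metrics
converge in $C^\infty$. So $g_{c,\rho}$ has the data $D$.

For a family which is bounded in every norm, the same constants
$\Gamma_K$ can be used throughout, and hence the same $Q_q$ and
$\mu_q$. The function $c_q$ depends only on the part $(X,\Xi)$ of
$D_q$. By \eqref{ham}, that part of $\Psi_q$ depends only on $c_q$. By
induction, $c$ depends only on the part $(X,\Xi)$ of $D$.
\end{proof}

\begin{thebibliography}{LOSU}
\frenchspacing

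\bibitem[AKN]{AKN} {\sc V. Arnold, V. Kozlov and A. Neishtadt},
Mathematical Aspects of Classical and Celestial Mechanics, 3rd ed.,
Springer (2006).

\bibitem[B]{B} {\sc J. Boman}, An example of non-uniqueness for a
generalized Radon transform, {\it J. Anal. Math.} {\bf 61}(1993),
395--401.

\bibitem[BI]{BI} {\sc D. Burago and S. Ivanov}, Boundary distance,
lens maps and entropy of geodesic flows of Finsler metrics,
{\it Geom. Topol.} {\bf 20}(2016), 469--490.

\bibitem[DS]{DS} {\sc C. De Lellis and L. Sz\'ekelyhidi}, Dissipative
continuous Euler flows, {\it Invent. Math.} {\bf 193}(2013), 377--407.

\bibitem[ES]{ES} {\sc N. Eptaminitakis and P. Stefanov}, Scattering
rigidity for Hamiltonian systems with an application to Finsler
geometry, arXiv:2603.06877.

\bibitem[FIO]{FIO} {\sc A. Feizmohammadi, J. Ilmavirta and
L. Oksanen}, The light ray transform in stationary and static
Lorentzian geometries, {\it J. Geom. Anal.} {\bf 31}(2021),
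3656--3682.

\bibitem[GGJ]{GGJ} {\sc Y. Guedes Bonthonneau, C. Guillarmou and
M. J\'ez\'equel}, Scattering rigidity for analytic metrics,
arXiv:2201.02100.

\bibitem[H]{H} {\sc R. Hamilton}, The inverse function theorem of Nash
and Moser, {\it Bull. Amer. Math. Soc.} {\bf 7}(1982), 65--222.

\bibitem[LOSU]{LOSU} {\sc M. Lassas, L. Oksanen, P. Stefanov and
G. Uhlmann}, The light ray transform on Lorentzian manifolds,
{\it Comm. Math. Phys.} {\bf 377}(2020), 1349--1379.

\bibitem[N1]{N1} {\sc J. Nash}, $C^1$ isometric imbeddings,
{\it Ann. of Math.} {\bf 60}(1954), 383--396.

\bibitem[N2]{N2} {\sc J. Nash}, The imbedding problem for Riemannian
manifolds, {\it Ann. of Math.} {\bf 63}(1956), 20--63.

\bibitem[ORS]{ORS} {\sc L. Oksanen, Rakesh and M. Salo}, Rigidity in
the Lorentzian Calder\'on problem with formally determined data,
preprint, 2024.

\bibitem[PU]{PU} {\sc L. Pestov and G. Uhlmann}, Two dimensional
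compact simple Riemannian manifolds are boundary distance rigid,
{\it Ann. of Math.} {\bf 161}(2005), 1093--1110.

\bibitem[S1]{S1} {\sc P. Stefanov}, Support theorems for the light ray
transform on analytic Lorentzian manifolds, {\it Proc. Amer. Math.
Soc.} {\bf 145}(2017), 1259--1274.

\bibitem[S2]{S2} {\sc P. Stefanov}, The Lorentzian scattering rigidity
problem and rigidity of stationary metrics, {\it J. Geom. Anal.}
{\bf 34}(2024).

\bibitem[S3]{S3} {\sc P. Stefanov}, Boundary determination and local
rigidity of analytic metrics in the Lorentzian scattering rigidity
problem, arXiv:2404.15541.

\bibitem[SUV]{SUV} {\sc P. Stefanov, G. Uhlmann and A. Vasy}, Local
and global boundary rigidity and the geodesic X-ray transform in the
normal gauge, {\it Ann. of Math.} {\bf 194}(2021), 1--95.

\bibitem[V]{V} {\sc J. Vargo}, A proof of lens rigidity in the
category of analytic metrics, {\it Math. Res. Lett.} {\bf 16}(2009),
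1057--1069; arXiv:0812.0827.

\bibitem[YZ]{YZ} {\sc Y. Yi and Y. Zhang}, Time separation and
scattering rigidity for analytic Lorentzian manifolds,
arXiv:2511.00832.

\end{thebibliography}
\end{document}
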